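# Sharp estimates for metastable lifetimes in large volume: Arrhenius' law for the stochastic Allen–Cahn equation in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Arrhenius law, uniform in the volume, for the renormalised stochastic Allen–Cahn equation (the dynamical $\Phi^4_2$ and $\Phi^4_3$ models). On a torus of side $L$ and at noise intensity $\varepsilon$, the relaxation time and the expected transition time between the two phases both equal $\exp\{(\frac{4\sqrt2}{3}+o(1))L^{d-1}/\varepsilon\}$. The error vanishes as $\varepsilon\to0$ and $L\to\infty$, with no relation imposed between the two, so the thermodynamic limit is covered. We also show that at every noise intensity the relaxation time is at most exponential in $L^{d-1}$. The proofs rely on correlation inequalities that hold uniformly in the ultraviolet cut-off, on stochastic localisation along a hierarchy of walls, and on sweeping a flat interface through the torus.

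*2020 Mathematics Subject Classification.* 60H15, 82C26 (primary), 81T08, 60K35 (secondary).

*Keywords and phrases.* Singular SPDEs, metastability, Arrhenius law, spectral gap, thermodynamic limit, correlation inequalities, stochastic localisation.

## 1 Introduction

A system with two stable phases passes from one to the other only after a long time. Arrhenius' law says that the logarithm of this time is the energy barrier divided by the temperature. For diffusions in finite dimension this follows from the theory of large deviations [FW98], and the prefactor is known as well [BEGK04].

The basic spatially extended example is the stochastic Allen–Cahn equation
$$du=[\Delta u+u-u^3]\,dt+\sqrt{2\varepsilon}\,dW, \tag{1.1}$$
driven by space-time white noise. On an interval, the exponent is due to Faris and Jona-Lasinio [FJL82]. The prefactor was obtained by Berglund and Gentz [BG13] and by Barret [Bar15]; see [BDG26] for the spectral gap. In dimensions two and three the equation has to be renormalised. A large-deviation principle is proved in [HW15], and Kramers' law on small two-dimensional tori in [BDW17, TW20].

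In all these works the domain is fixed while $\varepsilon\to0$. A phase transition, however, occurs in the opposite limit, where the side $L$ of the domain grows at fixed $\varepsilon$. The field then contains a positive density of droplets and is never uniformly close to a minimum of the energy. Moreover, the expected barrier is of order $L^{d-1}$, so any error proportional to the volume is fatal.

Much less is known in this regime. Bauerschmidt and Dagallier [BD24] proved that the relaxation time stays bounded throughout the high-temperature phase. At low temperature their criterion gives an upper bound that is exponential in the volume. Chandra, Gunaratnam and Weber [CGW22] proved a lower bound which, in our units and for $d=3$, reads $\exp(cL^2/\sqrt\varepsilon)$. For a lattice with fixed spacing, a lower bound of surface order holds in the whole low-temperature phase [GPPS25]. The closest analogue of our result is the computation of the exponent for the planar Ising model [Mar94, CGMS96], which uses bounded spins and planar contours.

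We prove that Arrhenius' law holds for (1.1) in dimensions two and three, uniformly in the volume. The barrier is the energy of two flat interfaces. The main difficulty is the upper bound on the transition time, since one has to exclude every deeper trap in a very large system of distributions.

As in [Mar94], we change the phase one slab at a time. Three estimates make this possible in the continuum.

- The relaxation time of a region is at most exponential in its volume to the power $(d-1)/d$. We obtain this from stochastic localisation [Eld13, CE22, BBD24] and the inequality of Ding, Song and Sun [DSS23]. That inequality was applied in [BD24] with a spatially constant mass. Here the mass is placed on successively finer walls.
- An arbitrarily rough boundary condition is dominated, in likelihood ratio and up to a small error, by a bounded external field. This is a static counterpart of coming down from infinity [MW20].
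- The free energy converges to its classical value, uniformly in the volume and in the cut-off.

Section 2 defines the model and states the results. Section 3 reduces them to three propositions. Section 4 collects a priori estimates, and Section 5 treats the free energy. The three propositions are proved in Sections 6, 7 and 8.

## 2 Results

### 2.1 The renormalised equation

Let $d\in\{2,3\}$, and let $L$ and $1/a$ be powers of two. On the discrete torus $(a\mathbb Z/L\mathbb Z)^d$ we write $\int$ for $a^d\sum$, $(\cdot,\cdot)$ for the corresponding scalar product, and $\nabla,\Delta$ for the discrete gradient and Laplacian. Set
$$C_t=(-\Delta+t-1)^{-1},\qquad c_a=C_2(0,0),\qquad r_a=3\varepsilon c_a-6\varepsilon^2\int C_2(0,x)^3\,dx .$$
The lattice equation
$$du=[\Delta u+(1+r_a)u-u^3]\,dt+\sqrt{2\varepsilon}\,dW \tag{2.1}$$
is reversible with respect to
$$\mu_a(d\varphi)\propto e^{-(V[\varphi]-r_a\|\varphi\|^2/2)/\varepsilon}d\varphi,\qquad V[\varphi]=\int\Big[\tfrac12|\nabla\varphi|^2+U(\varphi)\Big],\qquad U(u)=\tfrac14(u^2-1)^2 .$$
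Its Dirichlet form $\mathcal D(f)$ is $\varepsilon$ times the mean square norm of the $L^2$-gradient of $f$.

As $a\to0$, the stationary solutions of (2.1) converge in law, as continuous distribution-valued processes, to the stationary solution of the renormalised equation (1.1) on $(\mathbb R/L\mathbb Z)^d$. The limit is a reversible Markov process [DPD03, Hai14, HM18, ZZ18, GH21]. We denote its invariant measure by $\mu$. Nothing else from the theory of singular SPDEs will be used.

### 2.2 The deterministic equation

The minima of $V$ are the constants $\pm1$. On the line they are connected by the kink $\tanh(x/\sqrt2)$, whose energy is
$$\sigma=\int_{-1}^1\sqrt{2U(u)}\,du=\frac{2\sqrt2}{3}.$$
On a large torus one can go from $-1$ to $+1$ by creating two flat kinks and moving one of them around the torus. The largest energy along this path is approximately $2\sigma L^{d-1}$.

### 2.3 Main results

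The relaxation time $T_{\rm rel}$ is the inverse spectral gap. Equivalently, it is the smallest $T$ such that the stationary solution satisfies
$$\operatorname{Cov}(f(u_0),f(u_t))\le e^{-t/T}\operatorname{Var}_\mu f\qquad\text{for all } f\in L^2(\mu),\ t\ge0 .$$
Let $\bar u$ be the spatial mean of $u$. Define
$$\tau_+=\inf\{t\ge0:\bar u_t\ge\tfrac12\},$$
and let $\mathbb E^-$ be the expectation for the initial law $\mu(\,\cdot\mid\bar u\le-\frac12)$.

**Theorem 2.1 (Arrhenius' law, uniformly in the volume).** *Let $d\in\{2,3\}$. For every $\eta>0$ there exist $\varepsilon_0,L_0>0$ such that for all $\varepsilon\le\varepsilon_0$ and all dyadic $L\ge L_0$,*
$$e^{(2\sigma-\eta)L^{d-1}/\varepsilon}\le T_{\rm rel}\le e^{(2\sigma+\eta)L^{d-1}/\varepsilon}.$$
*The same bounds hold for $\mathbb E^-[\tau_+]$.*

Since $\varepsilon_0$ does not depend on $L$, one may let $L\to\infty$ first. The second result needs no smallness assumption.

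**Theorem 2.2 (Surface order at all temperatures).** *Let $d\in\{2,3\}$. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that $T_{\rm rel}\le\exp(C_\varepsilon L^{d-1})$ for all dyadic $L$.*

**Remark 2.3.** We determine the exponent and not the prefactor. At fixed $\varepsilon$ one expects $L^{1-d}\log T_{\rm rel}$ to converge to twice the surface tension of the field theory. Theorem 2.1 identifies the upper and lower limits to leading order in $\varepsilon$, but does not prove that they coincide.

## 3 Outline of the proof

We work on the lattice and put $S=L^{d-1}$. A statement holds *eventually* if there are $\varepsilon_0,L_0$ such that it holds for $\varepsilon\le\varepsilon_0$, $L\ge L_0$ and $a\le a_0(\varepsilon,L)$. We write $o(1)$ for a quantity that is eventually smaller than any given positive number. We write $o_a(1)$ for one that tends to zero with $a$ at fixed $\varepsilon$ and $L$.

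Constants $c,C$ do not depend on $a$, $L$ or $\varepsilon\le\varepsilon_0$. When an arbitrary $\varepsilon$ is allowed, they may depend on it.

### 3.1 Bottleneck and local relaxation

**Proposition 3.1 (Bottleneck).** *For $0\le m\le1$ and $\eta>0$, eventually*
$$\mu_a(|\bar\varphi|\le m)\le\exp\{-(2\sigma(1-m^2)-\eta)S/\varepsilon\}.$$

**Proposition 3.2 (Relaxation in a subvolume).** *Let $\varepsilon>0$ be arbitrary and $a\le a_0(\varepsilon,L)$. Let $\Lambda$ be a set of sites covered by $v$ unit cubes. Then $\mu_a$, conditioned on any values outside $\Lambda$, satisfies the Poincaré inequality $\operatorname{Var}f\le K\mathcal D(f)$ with*
$$K=\exp\{Cv^{(d-1)/d}/\varepsilon+C\log^2(2+L/\varepsilon)\}.$$

### 3.2 Sweeping an interface

Fix two powers of two $n$ and $w$, and let $\ell=L/n\ge4w$. For $1\le k<n$ put
$$I_k=\{0\le x_1\le k\ell\},\qquad O_k=\{k\ell+w\le x_1\le L-w\}.$$
These sets are separated by the two gaps $N_0=\{-w<x_1<0\}$ and $N_k=\{k\ell<x_1<k\ell+w\}$.

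Let $R=a^{-7/2}$, and call a configuration *moderate* if its absolute value is at most $R$ everywhere. We write $\mu_a(\zeta\mid\omega)$ for the conditional density of $\varphi|_{I_k}$ at $\zeta$, given $\varphi|_{O_k}=\omega$. Let $\pi_k$ be $\mu_a$ conditioned on $\varphi\equiv R$ on $O_k$.

**Proposition 3.3 (Minorisation).** *Under $\mu_a$, and under $\mu_a$ conditioned on any moderate $\omega$, the field is moderate with probability $1-o_a(1)$. Furthermore, for any $\eta>0$ and $n$ there is a $w$ such that eventually, for all moderate $\zeta$ on $I_k$ and $\omega$ on $O_k$,*
$$\mu_a(\zeta\mid\omega)\ge e^{-(2\sigma+\eta)S/\varepsilon}\,\pi_k(\zeta)\qquad(1\le k<n), \tag{3.1}$$
$$\pi_{k+1}(\zeta)\ge e^{-\eta S/\varepsilon}\,\pi_k(\zeta)\qquad(1\le k<n-1). \tag{3.2}$$
*Here $\pi_k(\zeta)$ and $\pi_{k+1}(\zeta)$ denote marginal densities on $I_k$.*

### 3.3 Proof of the main results

We first note how to pass to the continuum. Suppose that for bounded smooth $f$
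$$\operatorname{Var}_{\mu_a}f\le T\,\mathcal D(f)+o_a(1)\|f\|_\infty^2. \tag{3.3}$$
Apply this along the semigroup and use Gronwall's lemma. It gives
$$\operatorname{Cov}(f(u_0),f(u_t))\le e^{-t/T}\operatorname{Var}f+o_a(1)\|f\|_\infty^2 .$$
For bounded continuous cylinder functions this passes to the limit $a\to0$, and such functions are dense in $L^2(\mu)$. Hence $T_{\rm rel}\le T$.

**Proof of Theorem 2.2.** Apply Proposition 3.2 to the whole torus. ∎

**Proof of Theorem 2.1.** *Lower bounds.* Let $F$ be $\bar\varphi/\eta$ truncated to $[-1,1]$, where $\eta<1/4$. By Proposition 3.1, eventually
$$\mathcal D(F)\le e^{-(2\sigma-C\eta)S/\varepsilon}.$$
By the same proposition and symmetry, each of the sets $\{\pm\bar\varphi\ge3/4\}$ has probability at least $1/3$.

The forward–backward martingale decomposition [LZ88] and Doob's inequality give, for the stationary process,
$$\mathbb E\sup_{s\le t}|F(u_s)-F(u_0)|^2\le Ct\,\mathcal D(F).$$
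The resulting bound persists as $a\to0$. Its left-hand side is at least $2(1-e^{-t/T_{\rm rel}})\operatorname{Var}F$, and it is also at least $\frac43\mathbb P^-(\tau_+\le t)$. Both lower bounds follow.

*Upper bound on $T_{\rm rel}$.* Choose $n$ so large that Proposition 3.2 gives, eventually, $K\le e^{\eta S/\varepsilon}$ for slabs of thickness at most $2\ell$. Apply Proposition 3.3 with $\eta/n$ in place of $\eta$.

Let $\varphi$ have law $\mu_a$. Independently, construct $\zeta$ on $I_{n-1}$ as follows. Sample $\zeta|_{I_1}$ from $\pi_1$, and then extend it from $I_k$ to $I_{k+1}$ using the conditional law under $\pi_{k+1}$. By (3.2) and induction, the density of $\zeta|_{I_k}$ is at most $e^{\eta S/\varepsilon}\pi_k$ on moderate configurations. It follows by induction that $\zeta$ is moderate with probability $1-o_a(1)$.

Define a path of configurations $\varphi^0,\dots,\varphi^n$:

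- $\varphi^0=\varphi$.
- For $1\le k<n$, $\varphi^k$ equals $\zeta$ on $I_k$ and $\varphi$ on $O_k$. In the two gaps it is sampled from $\mu_a$ conditioned on these values. By the spatial Markov property we can use the same sample in $N_0$ for all $k$.
- $\varphi^n$ equals $\zeta$ on $I_{n-1}$ and is sampled elsewhere from $\mu_a(\cdot\mid\zeta)$, independently of $\varphi$.

Let $\mathcal G$ be the event that $\varphi$ and $\zeta$ are moderate. For $1\le k<n$, the density of $\varphi^k$ on $\mathcal G$ with respect to $\mu_a$ is at most $e^{\eta S/\varepsilon}\pi_k(\zeta)/\mu_a(\zeta\mid\omega)$. By (3.1) this is at most
$$\rho=2e^{(2\sigma+2\eta)S/\varepsilon}.$$
The same bound holds for $k=0$, and for $k=n$ by averaging (3.1) over moderate $\omega$.

The configurations $\varphi^k$ and $\varphi^{k+1}$ agree outside a slab $\Lambda_k$ of thickness at most $2\ell$. We add and subtract the conditional mean of $f$ given the field outside $\Lambda_k$, and obtain
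$$\mathbb E\big[1_{\mathcal G}(f(\varphi^k)-f(\varphi^{k+1}))^2\big]\le4\rho\,\mu_a\big[\operatorname{Var}(f\mid\varphi|_{\Lambda_k^c})\big]\le4\rho K\mathcal D(f).$$
Since $\varphi^0$ and $\varphi^n$ are independent,
$$\operatorname{Var}_{\mu_a}f\le\mathbb E(f(\varphi^0)-f(\varphi^n))^2\le4n^2\rho K\,\mathcal D(f)+o_a(1)\|f\|_\infty^2 .$$
This is (3.3), with $T\le e^{(2\sigma+4\eta)S/\varepsilon}$ eventually.

*Upper bound on $\mathbb E^-[\tau_+]$.* Let $A=\{\bar u<1/2\}$, so that $\mu(A^c)\ge1/3$. Let $P$ be the transition operator at time $T_{\rm rel}$. The operator $1_AP1_A$ has norm at most $1-(1-e^{-1})/3$ on $L^2(\mu)$. Thus $\tau_+/T_{\rm rel}$ has a geometric tail under $\mu$. Since $\mu(\bar u\le-\frac12)\ge\frac13$, we get $\mathbb E^-[\tau_+]\le CT_{\rm rel}$. ∎

## 4 A priori estimates

### 4.1 Correlation inequalities

For a mass $\mathfrak m\ge0$ and a field $h$, both functions of the site, let $\langle\cdot\rangle^{\mathfrak m}_h$ be the expectation for $\mu_a$ reweighted by
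$$\exp\{((h,\varphi)-\tfrac12(\varphi,\mathfrak m\varphi))/\varepsilon\}.$$
An infinite mass pins $\varphi$ to zero. Conditioning on the values outside $\Lambda$ amounts to an infinite mass outside $\Lambda$, together with a field equal at each site to $a^{-2}$ times the sum of the neighbouring outside values. Put
$$\Psi^{\mathfrak m}(h)=\varepsilon\log\langle e^{(h,\varphi)/\varepsilon}\rangle_0^{\mathfrak m},\qquad m^{\mathfrak m}_h=\langle\varphi\rangle^{\mathfrak m}_h,\qquad G^{\mathfrak m}_h(x,y)=\varepsilon^{-1}\langle\varphi_x;\varphi_y\rangle^{\mathfrak m}_h .$$
We write $G^{\mathfrak m}=G^{\mathfrak m}_0$. For a constant mass $t$, let $\chi_t=\int G^t(0,x)dx$.

We use the following inequalities. Those proved for Ising models carry over by the approximation of Simon and Griffiths [SG73]. See [FFS92] for (I1)–(I3).

**(I1) FKG.** Increasing functions are positively correlated. In particular, the measure increases stochastically with $h$.

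**(I2) Griffiths, Ginibre.** The kernel $G^{\mathfrak m}$ decreases with $\mathfrak m$, and so do $m^{\mathfrak m}_h$ and $\Psi^{\mathfrak m}(h)$ for $h\ge0$. For any $h$ we have $|m_h^{\mathfrak m}|\le m_{|h|}^{\mathfrak m}$, and $\Psi^{\mathfrak m}(|h|)-\Psi^{\mathfrak m}(h)$ decreases with $\mathfrak m$.

**(I3) GHS, Lebowitz.** The magnetisation is concave in a constant field $h\ge0$, and $-\partial_tG^t\le G^t*G^t$.

**(I4) Ding–Song–Sun** [DSS23]. For any $h$ and any $X\ge0$,
$$0\le G^{\mathfrak m}_h\le G^{\mathfrak m},\qquad 0\le m^{\mathfrak m}_{h+X}-m^{\mathfrak m}_h\le2m^{\mathfrak m}_{X/2}.$$

**(I5) Shlosman** [Shl86]. At zero field, all joint cumulants of order $2k$ have the sign $(-1)^{k-1}$.

**(I6) Gaussian domination** [FSS76, FILS78]. For constants $s,h$ define
$$p(s,h)=\varepsilon L^{-d}\log\mu_a\Big[\exp\Big\{\varepsilon^{-1}\!\int\big[h\varphi-\tfrac s2(\varphi^2-\varepsilon c_a)\big]\Big\}\Big].$$
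Then for all functions $s,h$ and all vector fields $v$,
$$\varepsilon\log\mu_a\Big[\exp\Big\{\varepsilon^{-1}\!\int\big[h\varphi-\tfrac s2(\varphi^2-\varepsilon c_a)+v\cdot\nabla\varphi\big]\Big\}\Big]\le\int\big[p(s(x),h(x))+\tfrac12|v|^2\big].$$

The last statement combines the chessboard estimate with Gaussian domination, and has the same proof. One completes the square in $v$ and reflects in planes between sites. Each reflection removes $v$ on the cut bonds, and repeated reflection of a maximiser makes $s$ and $h$ constant.

As usual, Gaussian domination also gives the infrared bound $\hat G^t_h(k)\le|k|^{-2}$ for constant $t$ and $h$. Here $|k|^2$ is the symbol of $-\Delta$.

### 4.2 Noisy observations

Let $D\ge0$ be a function and $\xi$ a spatial white noise. Under $\langle\cdot\rangle_h^{\mathfrak m}$, consider the observation
$$Y=D\varphi+\sqrt{\varepsilon D}\,\xi .$$
The conditional law of $\varphi$ given $Y$ is $\langle\cdot\rangle^{\mathfrak m+D}_{h+Y}$. On the support of $D$, the density of $Y$ is proportional to
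$$\exp\{(\Psi^{\mathfrak m+D}(h+Y)-\tfrac12(Y,D^{-1}Y))/\varepsilon\}. \tag{4.1}$$
This law satisfies the FKG lattice condition, increases with $h$, and has mean $Dm^{\mathfrak m}_h$. We denote its expectation by $\mathbb E_h$.

We measure the interaction of two fields by
$$\Gamma_h(X,X')=\Psi^{\mathfrak m}(h+X+X')-\Psi^{\mathfrak m}(h+X)-\Psi^{\mathfrak m}(h+X')+\Psi^{\mathfrak m}(h).$$
For $X,X'\ge0$ and any choice of signs, (I1) shows that $|\Gamma_h(\pm X,\pm X')|$ increases with $X$ and $X'$. By (I4),
$$|\Gamma_h(\pm X,\pm X')|\le2(X,m^{\mathfrak m}_{X'/2}). \tag{4.2}$$

**Lemma 4.1.** *Let $X,X'\ge0$ and $\kappa=2m^{\mathfrak m+D}_{X/2}$. For every $h$:*

*(a) $G^{\mathfrak m}\le G^{\mathfrak m+D}+G^{\mathfrak m+D}DG^{\mathfrak m}$ pointwise;*

*(b) $m^{\mathfrak m}_X\le G^{\mathfrak m+D}(X+Dm^{\mathfrak m}_X)$;*

*(c) $m^{\mathfrak m}_{h+X}\le m^{\mathfrak m}_{h+D\kappa}+\kappa$;*

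*(d) $\Gamma_h(X,X')\le(D\kappa,m^{\mathfrak m}_{h+X+X'}-m^{\mathfrak m}_h)+(\kappa,X')$.*

**Proof.** By (I4), the map $Y\mapsto G^{\mathfrak m+D}Y-m_Y^{\mathfrak m+D}$ is odd and increasing.

(a) Decompose the covariance by conditioning on $Y$. The conditional covariance is at most $\varepsilon G^{\mathfrak m+D}$. By FKG,
$$\mathbb E_0[m_Y^{\mathfrak m+D}(x)\,m_Y^{\mathfrak m+D}(y)]\le\mathbb E_0[(G^{\mathfrak m+D}Y)(x)\,m_Y^{\mathfrak m+D}(y)]=\varepsilon(G^{\mathfrak m+D}DG^{\mathfrak m})(x,y).$$

(b) Under $\mathbb E_X$, the field $X+Y$ stochastically dominates a symmetric one. The odd increasing map above therefore has nonnegative mean at $X+Y$.

(c) Put
$$g_h(Y)=\Psi^{\mathfrak m+D}(h+X+Y)-\Psi^{\mathfrak m+D}(h+Y).$$
By (I4), $0\le\nabla g_h\le\kappa$. Hence the law of $Y$ under $\mathbb E_{h+X}$ is dominated by (4.1) tilted by $e^{(\kappa,Y)/\varepsilon}$. That tilted law is the law of $Y+D\kappa$ under $\mathbb E_{h+D\kappa}$. Therefore
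$$m^{\mathfrak m}_{h+X}\le\mathbb E_{h+X}[m^{\mathfrak m+D}_{h+Y}]+\kappa\le\mathbb E_{h+D\kappa}[m^{\mathfrak m+D}_{h+D\kappa+Y}]+\kappa=m^{\mathfrak m}_{h+D\kappa}+\kappa .$$

(d) Two applications of Jensen's inequality give
$$\Gamma_h(X,X')\le\mathbb E_{h+X+X'}[g_{h+X'}]-\mathbb E_h[g_h].$$
Now $g_{h+X'}\le g_h+(\kappa,X')$, and $(\kappa,Y)-g_h(Y)$ is increasing in $Y$. The claim follows from the stochastic ordering of the two laws. ∎

### 4.3 Large masses

The ultraviolet behaviour of the model enters only through the next lemma. It follows from the skeleton inequalities [BFS83a] and the resulting bounds of [BFS83b, Section 6], in the form established for the torus in [BD24, Section 4]. After rescaling $\varphi$ by $\sqrt\varepsilon$, the coupling constant in these references is $\varepsilon$.

**Lemma 4.2.** *Uniformly in $a$ and $L\ge1$:*

*(a) There are $t_0\ge2$ and an integrable function $\varpi$ on $[t_0,\infty)$ with $|\chi_t-1/t|\le\varpi(t)$. They can be chosen independently of $\varepsilon\le\varepsilon_0$.*

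*(b) As $\varepsilon\to0$, $\|G^t-C_t\|_{L^1}+\|G^t-C_t\|_{L^\infty}\to0$, locally uniformly in $t\ge2$.*

*(c) For constant $h$, the coefficient of $-h^4$ in $L^{-d}\Psi^t(h)$ is at least $\frac14\chi_t^4(1-C\varepsilon\|G^t\|_{L^2}^2)$.*

Since $\chi_t$ is monotone, (a) implies that $t\chi_t\to1$ uniformly as $t\to\infty$. Combining $\hat G^t\le\chi_t$ with the infrared bound then gives $\|G^t\|_{L^2}\to0$ uniformly.

**Lemma 4.3.** *For $t_0\le t\le a^{-2}$ and $\rho\ge0$,*
$$\int_{|x|\ge\rho}G^t(0,x)\,dx\le Ct^{-1}e^{-c\rho\sqrt t}.$$

**Proof.** Let $\alpha=c\sqrt t\le1/a$ and
$$W(x)=\cosh\big(\tfrac{\alpha L}\pi\sin\tfrac{\pi x_1}L\big).$$
The addition formulas give $W(x+y)+W(x-y)\le2W(x)W(y)$. Put $z(s)=s^2\int(W-1)G^s$. By (I3) and the symmetry of $G^s$,
$$-z'\le2(\chi_s-1/s)z+z^2/s^2 .$$
On a fixed lattice, as $s\to\infty$, $s^2G^s(0,x)$ tends to $a^{-d-2}$ at the neighbours of the origin and to zero at all other $x\ne0$. Hence $z(\infty)\le C\alpha^2$. Integrating down from infinity gives $z(t)\le C\alpha^2$, provided $c$ is small. Thus $\int WG^t\le C/t$, and the same holds in each coordinate direction. ∎

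## 5 The free energy

**Proposition 5.1.**

*(a) For any $\varepsilon>0$ and constant fields $H\ge1$, one has $m^0_H\le CH^{1/3}$.*

*(b) For $s\in\{0,1\}$, uniformly for bounded $h$,*
$$p(s,h)\le\sup_u\,[hu-\tfrac s2u^2-U(u)]+o(1).$$

*(c) Uniformly over functions $h,u$ such that $h$, $u$ and $\Delta u$ are bounded by a fixed constant,*
$$\Psi^0(h)\ge(h,u)-V[u]-o(1)L^d .$$

The proof integrates the flow in the mass. Majorising such a flow by a Hamilton–Jacobi equation is an idea from [BK87].

### 5.1 Taylor coefficients

For constant $h$ let $\psi_t(h)=L^{-d}\Psi^t(h)$. Differentiation in $t$ gives
$$-\partial_t\psi_t=\tfrac12(\partial_h\psi_t)^2+\tfrac\varepsilon2\big(G^t_h(0,0)-G^t(0,0)\big). \tag{5.1}$$
By (I5) we can write
$$\psi_t(h)=\sum_{k\ge1}(-1)^{k-1}a_kh^{2k},\qquad\tfrac\varepsilon2(G^t_h-G^t)(0,0)=\sum_{k\ge1}(-1)^k\ell_kh^{2k},$$
with $a_k,\ell_k\ge0$ and $a_1=\chi_t/2$.

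Let $\gamma(t)=t^{-1}\exp\int_t^\infty(\chi_s-1/s)\,ds$, so that $\gamma'=-\chi\gamma$ and $t\gamma\to1$ uniformly. Put $b_k=a_k/\gamma^{2k}$. For $k\ge2$, (5.1) becomes
$$-b_k'=2\gamma^2\sum_{i+j=k+1,\ i,j\ge2}ij\,b_ib_j-\ell_k/\gamma^{2k}. \tag{5.2}$$
On a fixed lattice, Laplace's method gives $b_2(\infty)=1/4$, and $b_k(\infty)=0$ for $k\ge3$.

In particular $b_2\le1/4$. For $k\ge3$, dropping $\ell_k$ shows that the numbers $\beta_k=\sup_{t\ge t_0}kt^{k-2}b_k$ satisfy $\beta_k\le C\sum\beta_i\beta_j$, with the same range of summation. This is the Catalan recursion, so $\beta_k\le C^k$. Integrating (5.2) once more, we get
$$a_k\le C^kt^{-(3k-2)},\qquad\int_t^\infty s^{2k}\ell_k\,ds\le C^kt^{-(k-2)}\quad(k\ge3). \tag{5.3}$$
By Lemma 4.2(c), $b_2\to1/4$ uniformly as $t\to\infty$. Hence, uniformly,
$$t^4a_2\to\tfrac14,\qquad\int_t^\infty s^4\ell_2\,ds\to0. \tag{5.4}$$
Finally $2\ell_1=\chi^2(1-(1/\chi)')$. Lemma 4.2(b) therefore gives, for fixed $t$,
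$$\int_t^{2t}s^2\ell_1\,ds\to0\quad\text{as }\varepsilon\to0. \tag{5.5}$$

These bounds also control fields that are not constant. By (I5), translation invariance and the inequality of arithmetic and geometric means, the term of order $2k$ in $\Psi^t(h)$ is at most $a_k\int h^{2k}$ in absolute value. Likewise, the term of order $2k$ in $\frac\varepsilon2\int G^t_h(x,x)dx$ is at most $\ell_k\int h^{2k}$. The series converge for $|h|\le ct^{3/2}$.

### 5.2 Proof of Proposition 5.1

(a) Take $h=\theta t^{3/2}$ with $\theta$ small and fixed. By (5.3) and (5.4), for $t$ large enough,
$$t\,m^t_h/h\le t\chi_t-4t^4a_2\theta^2+C\theta^4\le1-\theta^2/2 .$$
By concavity the same bound holds for larger $h$. Consequently
$$\psi_t(h)\le(1-\theta^2/2)\frac{h^2}{2t}+Ct^2\qquad\text{for all }h .$$
The last term of (5.1) is nonpositive by (I4). Following the curve $\dot h=\partial_h\psi_t$ from $h=H$, we find
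$$\psi_0(H)\le\sup_h\Big[\psi_t(h)-\frac{(h-H)^2}{2t}\Big]\le Ct^2+CH^2/t .$$
Take $t=CH^{2/3}$, and use $m_H^0\le\psi_0(2H)/H$.

(b), (c) Fix a large $T_0$ and a constant $A$. By (5.3)–(5.5) we can choose $T\in[T_0,2T_0]$, depending on $a,L,\varepsilon$, such that
$$T\sum_k\ell_k(T)(AT)^{2k}\le\delta. \tag{5.6}$$
Here and below, $\delta$ is a quantity that becomes small when first $T_0$ is taken large and then $\varepsilon$ small.

For the upper bound, suppose first that $h\ge h_0>0$. By (I2) and (I3), the susceptibility in the field $h$ is at most $m^0_{h_0}/h_0$. The infrared bound then gives $G^t_h(0,0)\le c_a+C(h_0)$, and so
$$-\partial_tp(t,h)\le\tfrac12(\partial_hp)^2+C(h_0)\varepsilon .$$
The same curve as in (a) yields
$$p(s,h)\le p(T,0)+\sup_{u\ge0}J(u)+\delta,\qquad J(u)=\psi_T(h+(T-s)u)-\tfrac12(T-s)u^2 .$$
For bounded $u$, the expansion of Section 5.1 and Lemma 4.2(b) give
$$J(u)=hu+\tfrac12(1-s)u^2-\tfrac14u^4+O(\delta),$$
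and the same approximation holds for $J'$. The function $J'$ is concave, nonnegative at $0$, and negative at a fixed large $u$. The supremum is thus attained in a bounded interval, and
$$p(s,h)\le p(T,0)+\tfrac14+\sup_u[hu-\tfrac s2u^2-U(u)]+\delta. \tag{5.7}$$
Since $p$ is even in $h$ and increasing in $|h|$, and $h_0$ is arbitrary, this extends to all bounded $h$.

For the lower bound, let $h'=h+Tu$. Jensen's inequality under $\langle\cdot\rangle^T_{h'}$ gives, with $m=m^T_{h'}$,
$$\Psi^0(h)\ge L^dp(T,0)+\Psi^T(h')+\tfrac T2\|m\|^2-T(u,m)+\tfrac{\varepsilon T}2\int(G^T_{h'}(x,x)-c_a)\,dx .$$
The third and fourth terms add up to at least $-T\|u\|^2/2$. The last term is at least $-\delta L^d$, by (5.6) and Lemma 4.2(b). Moreover,
$$\Psi^T(h')\ge\tfrac12(h',C_Th')-\tfrac14\int u^4-\delta L^d,$$
$$(h',C_Th')=(T+1)\|u\|^2-\|\nabla u\|^2+2(h,u)+O(L^d/T).$$
Therefore
$$\Psi^0(h)\ge L^d\big(p(T,0)+\tfrac14\big)+(h,u)-V[u]-\delta L^d. \tag{5.8}$$
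Taking $s=h=0$ in (5.7), and $h=0$, $u=1$ in (5.8), shows that $|p(T,0)+\frac14|\le\delta$. Both claims follow. ∎

By (a), $\mu_a[\exp(\varepsilon^{-1}\int_B\varphi)]\le e^{C/\varepsilon}$ for a unit cube $B$. Hence $\int_B\varphi$ has bounded second moment. Since $G^0$ is nonnegative and translation invariant, we deduce
$$\sup_x\int_BG^0(x,y)\,dy\le C/\varepsilon. \tag{5.9}$$

## 6 Relaxation in a subvolume

**Proof of Proposition 3.2.** We start from the conditioned measure, which has infinite mass outside $\Lambda$. We observe the field as in Section 4.2, continuously in a parameter $t$, at unit rate on a set $\mathcal W(t)\subset\Lambda$. Let $\mathfrak m(t)$ be the accumulated mass.

The conditional mean of $f$ is a martingale. Its quadratic variation grows at the rate $\varepsilon^{-1}\|\operatorname{Cov}_t(f,\varphi)\|^2_{L^2(\mathcal W(t))}$. By the Cauchy–Schwarz inequality and (I4),
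$$\frac d{dt}\mathbb E\operatorname{Var}_tf\ge-\mathcal N(t)\,\mathbb E\operatorname{Var}_tf,\qquad\mathcal N(t)=\sup_{x\in\mathcal W(t)}\int_{\mathcal W(t)}G^{\mathfrak m(t)}(x,y)\,dy. \tag{6.1}$$
The expected Dirichlet form does not change with $t$. It thus suffices to reach a measure with a good Poincaré constant while keeping $\int\mathcal N$ small.

*The walls.* Choose $J$ with $2^J\le v^{1/d}<2^{J+1}$, and put $\lambda_j=2^{J-j}$. Let $\Sigma_j$ be the union of the hyperplanes $\{x_i\in z_i+\lambda_j\mathbb Z\}$. By averaging over $z\in\mathbb Z^d$, we can arrange that at most $Cv/\lambda_0\le C\lambda_0^{d-1}$ of the given unit cubes lie within distance $1$ of $\Sigma_0$.

Let $T=C_1\log^2(2+L/\varepsilon)$ with $C_1$ large, and assume $a^{-2}\ge T$. We run stages $j=0,\dots,J$. In stage $j$, the parameter $t$ goes from $0$ to $T$, and
$$\mathcal W(t)=\{x\in\Lambda:\operatorname{dist}(x,\Sigma_j)\le\tfrac12+\tfrac14(1+t)^{-1/4}\}.$$

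*Completed walls decouple the cells.* Let $j\ge1$, let $Q$ be a cell of $\Sigma_{j-1}$, and let $x\in Q$. We claim that
$$\int_{Q^c}G^{\mathfrak m}(x,y)\,dy\le1. \tag{6.2}$$
Within distance $1/2$ of $\partial Q$ the mass is at least $T$. Let $\mathfrak m'$ be obtained from $\mathfrak m$ by raising the mass to at least $T$ on $Q^c$. Lemma 4.1(a) and its transpose give
$$G^{\mathfrak m}\le G^{\mathfrak m'}+TG^{\mathfrak m'}1_{\rm out}G^0,\qquad G^{\mathfrak m'}\le G^T+TG^01_{\rm in}G^T .$$
Here "in" and "out" are the parts of $Q$ and $Q^c$ at distance more than $1/2$ from $\partial Q$. By (5.9), the rows of $G^0$ have integral at most $CL^d/\varepsilon$. By Lemma 4.3, the left-hand side of (6.2) is then at most
$$\chi_T+C(TL^d/\varepsilon)^2e^{-c\sqrt T}\le1 .$$

Combining (6.2) with (5.9), and using the choice of $z$ when $j=0$, we get for every point $x$ and every translation $y'$
$$\int_{\mathcal W(t)+y'}G^{\mathfrak m}(x,y)\,dy\le C\lambda_j^{d-1}/\varepsilon. \tag{6.3}$$

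*The cost of one stage.* For $t\le2t_0$ we bound $\mathcal N(t)$ by (6.3). For $t>2t_0$, let $D=(t/2-\mathfrak m)_+$ and $G'=G^{t/2}$. The support of $D$ avoids $\mathcal W(t/2)$, so it is at distance at least $ct^{-1/4}$ from $\mathcal W(t)$. Lemma 4.1(a), used on both sides, gives
$$G^{\mathfrak m}\le G'+G'DG'+G'DG^{\mathfrak m}DG' .$$
The first two terms contribute at most $C/t$ to $\mathcal N(t)$.

For the third, let $\theta=Ce^{-ct^{1/4}}$. By Lemma 4.3, the rows of $G'D$ indexed by $\mathcal W(t)$ have integral at most $\theta$. Also, $DG'1_{\mathcal W(t)}$ is bounded by a superposition of translates of $1_{\mathcal W(t)}$ of total weight $\theta$. By (6.3),
$$\mathcal N(t)\le C/t+C\theta^2\lambda_j^{d-1}/\varepsilon .$$
Stage $j$ therefore costs at most $C\lambda_j^{d-1}/\varepsilon+C\log T$. The sum over $j$ is at most
$$Cv^{(d-1)/d}/\varepsilon+C\log^2(2+L/\varepsilon).$$

*Conclusion.* After stage $J$ the mass is at least $T$ everywhere. We continue by observing all of $\Lambda$ for a further time $s$. By Lemma 4.2(a), this costs at most $\log(1+s/T)+C$. For large $s$ the conditional measure is uniformly log-concave, with Poincaré constant at most $(T+s-1-r_a)^{-1}$. Letting $s\to\infty$ in (6.1) completes the proof. ∎

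## 7 The bottleneck

### 7.1 An effective energy

Tile the torus by cells $B$ of dyadic side $b\le1$. Let $\varphi_B$ be the average of $\varphi$ over $B$, and let $\tilde\varphi_B$ be its truncation to $[-1,1]$. For neighbouring cells $e=(B,B')$, write $\nabla_e\varphi=(\varphi_{B'}-\varphi_B)/b$, and similarly for $\tilde\varphi$. For a set $\mathcal B$ of cells, define
$$E_{\mathcal B}=b^d\sum_{B\in\mathcal B}U(\tilde\varphi_B)+\frac{b^d}2\sum_{e\subset\mathcal B}(\nabla_e\tilde\varphi)^2 .$$

**Lemma 7.1.** *Let $0<\eta<1/2$, $b^2\le\eta/2$ and $\eta'>0$. Eventually, for every $\mathcal B$,*
$$\mu_a[e^{(1-\eta)E_{\mathcal B}/\varepsilon}]\le e^{\eta'|\mathcal B|/\varepsilon}.$$

**Proof.** Choose a subset $\mathcal B'\subset\mathcal B$, numbers $u_B\in[-1,1]$ and numbers $v_e\in[-2/b,2/b]$. Set
$$\mathcal L=b^d\sum_{B\in\mathcal B'}\big[u_B^3\varphi_B-\tfrac12\varphi_B^2-\tfrac34u_B^4+\tfrac14\big]+b^d\sum_{e\subset\mathcal B}\big[v_e\nabla_e\varphi-\tfrac12v_e^2\big].$$
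If we take $\mathcal B'=\{B:|\varphi_B|\le1\}$, $u_B=\varphi_B$ and $v_e=\nabla_e\tilde\varphi$, then $\mathcal L\ge E_{\mathcal B}$. Restricting the parameters to fixed finite grids loses at most $\eta'|\mathcal B|/2$ and leaves $C^{|\mathcal B|}$ choices. So it suffices to estimate a fixed $\mathcal L$.

Let $\Pi$ be the projection on functions that are supported in the cells of $\mathcal B'$ and have mean zero in each of them. Put
$$Q=\|\Pi\varphi\|^2-\varepsilon c_ab^d|\mathcal B'| .$$
Each $\nabla_e\varphi$ is an average of lattice derivatives. Hence $b^d\sum v_e\nabla_e\varphi=\int v\cdot\nabla\varphi$ for a vector field with $\|v\|^2\le b^d\sum v_e^2$. By Proposition 5.1(b), $p(1,u^3)\le\frac34u^4-\frac14+o(1)$. Thus (I6) gives
$$\mu_a[e^{(\mathcal L-Q/2)/\varepsilon}]\le e^{o(1)|\mathcal B|/\varepsilon}. \tag{7.1}$$

Next, let $\mathcal K=\Pi(-\Delta)^{-1}\Pi$. Comparison with the Neumann Laplacians of the cells gives $\|\mathcal K\|\le b^2$ and $\operatorname{Tr}\mathcal K^2\le C|\mathcal B'|$. For a normalised Fourier mode $e_k$, Poincaré's inequality in each cell gives
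$$\|\Pi e_k\|^2\le b^d|\mathcal B'|L^{-d}\min(1,b^2|k|^2).$$
Summing over $k$ yields $\operatorname{Tr}\mathcal K\le b^d|\mathcal B'|(c_a+C(b))$.

Write the exponential of $\|\Pi\varphi\|^2$ as a Gaussian average of exponentials of linear functions, and apply (I6) with $s=h=0$. For $\theta b^2\le1/2$ we obtain
$$\mu_a[e^{\theta Q/2\varepsilon}]\le\det(1-\theta\mathcal K)^{-1/2}e^{-\theta c_ab^d|\mathcal B'|/2}\le e^{C(\theta,b)|\mathcal B|}. \tag{7.2}$$
Hölder's inequality, with $\theta=(1-\eta)/\eta$, combines (7.1) and (7.2) into the claim. ∎

We also have to control averages outside $[-1,1]$. Proposition 5.1(b) gives
$$p(0,\theta)\le\theta+\theta^2/4+o(1)\qquad(\theta\ge0). \tag{7.3}$$
Apply (I6) with a field equal to $0$ or $\pm\theta$ in each cell, and sum over these choices. For any $\mathcal B$,
$$\mu_a\Big[\exp\Big\{\frac{\theta b^d}\varepsilon\sum_{B\in\mathcal B}(|\varphi_B|-1)_+\Big\}\Big]\le3^{|\mathcal B|}\exp\Big\{\frac{b^d|\mathcal B|}\varepsilon\Big(\frac{\theta^2}4+o(1)\Big)\Big\}. \tag{7.4}$$

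### 7.2 Proof of Proposition 3.1

The separation into small and large contours follows [BIV00, CGW22]. The energy inequality is that of Modica and Mortola [MM77].

Fix a small $\eta$, and then a small $b$. The cell centres are the vertices of a lattice of cubes. Split each cube into $d!$ simplices in the standard way, and let $u$ be the piecewise affine interpolation of $\tilde\varphi$. Each simplex has exactly one edge in each coordinate direction, and $\sqrt U$ is Lipschitz on $[-1,1]$. So for small $b$, any union $\mathcal C$ of cubes with vertex set $\mathcal B$ satisfies
$$\int_{\mathcal C}\big[\tfrac12|\nabla u|^2+U(u)\big]\le(1+2\eta)E_{\mathcal B}. \tag{7.5}$$

Call a closed cube *bad* if $|u|<1-\eta$ somewhere in it. If $\mathcal C$ consists of $j$ bad cubes, then $E_{\mathcal B}\ge c_1j$, with $c_1=c_1(\eta,b)>0$. Lemma 7.1 with $\eta'$ small therefore gives, eventually,
$$\mu_a\big[e^{(1-2\eta)E_{\mathcal B}/\varepsilon};\ \text{all cubes of }\mathcal C\text{ are bad}\big]\le e^{-c_2j/\varepsilon}. \tag{7.6}$$

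A *cluster* is a connected component of the union of the bad cubes. It is *large* if it has more than $\log L$ cubes, and *small* otherwise. At most $C^j$ connected sets of $j$ cubes contain a given cube. Let $E_*$ be $E_{\mathcal B}$ for the vertices of all large clusters. Summing (7.6) over all possible families of large clusters gives, eventually,
$$\mu_a[e^{(1-2\eta)E_*/\varepsilon}]\le\exp\Big\{(L/b)^d\sum_{j>\log L}(Ce^{-c_2/\varepsilon})^j\Big\}\le2. \tag{7.7}$$

Let $Z$ be the sum of $j^d$ over the small clusters, where $j$ is the number of cubes. Put $\lambda=c_2/(2\varepsilon\log^dL)$. Expand $e^{\lambda Z}$ as a product of factors $1+(e^{\lambda j^d}-1)$ and use (7.6). This gives
$$\mu_a[e^{\lambda Z}]\le\exp\Big\{(L/b)^d\sum_j\lambda j^d(Ce^{-c_2/2\varepsilon})^j\Big\}=e^{o(1)\lambda L^d}.$$
Together with (7.4) for $\theta=\eta$, it follows that
$$b^dZ\le\eta L^d,\qquad b^d\sum_B(|\varphi_B|-1)_+\le\eta L^d, \tag{7.8}$$
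outside an event of probability $\exp\{-cL^d/(\varepsilon\log^dL)\}$. This probability is negligible.

Suppose now that (7.8) holds, that $|\bar\varphi|\le m$, and that $E_*\le2\sigma S$. The large clusters then have volume $O(S)$, so the bad cubes fill a fraction at most $C\eta$ of the torus.

For almost every $s$ with $|s|<1-\eta$, the boundary of $\{u>s\}$ lies in the bad cubes, and its part in each cluster is a closed hypersurface. In a small cluster of $j$ cubes, this hypersurface bounds a region of volume at most $(jb)^d$. Take the symmetric difference of $\{u>s\}$ with all these regions. We obtain a set $A_s$ whose boundary is the part of $\{u=s\}$ in the large clusters. Its volume fraction is
$$\nu_s=\tfrac12(1+\bar\varphi)+O(\eta).$$

Hadwiger's isoperimetric inequality [Had72] states that a subset of the cubic torus with volume fraction $\nu$ has perimeter at least $8\nu(1-\nu)S$. (This follows from its form for the cube by Steiner symmetrisation in each coordinate.) By (7.5) and the coarea formula,
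$$(1+2\eta)E_*\ge\int_{-1+\eta}^{1-\eta}\sqrt{2U(s)}\,|\partial A_s|\,ds\ge(2\sigma(1-m^2)-C\eta)S .$$
The last lower bound also holds trivially when $E_*>2\sigma S$. Markov's inequality and (7.7) conclude the proof. ∎

**Corollary 7.2.** *For any two cells $B,B'$ of side $b=1$, one has $\mu_a[\varphi_B\tilde\varphi_{B'}]\ge1-o(1)$.*

**Proof.** By (7.4) for a single cell and arbitrary $\theta$, $\mu_a|\varphi_B-\tilde\varphi_B|=o(1)$. Let $M$ be the average of all $\tilde\varphi_B$. Proposition 3.1 then gives $\mu_a|M|\ge1-o(1)$. By translation invariance, for every cell,
$$\mu_a|\tilde\varphi_B-\operatorname{sgn}M|=1-\mu_a|M|=o(1),$$
and the claim follows. ∎

## 8 The cost of an interface

### 8.1 Large boundary fields

**Lemma 8.1.** *For every $\eta>0$ there is an $H_*$ with the following property. Let $A$ and $A'$ be at distance at least $3$, each a union of at most two slabs orthogonal to $e_1$. Let $A_+$ and $A'_+$ be their $1$-neighbourhoods. If $0\le X\le a^{-6}1_A$ and $0\le X'\le a^{-6}1_{A'}$, then for any $\mathfrak m$, any $h$ and any choice of signs,*
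$$|\Gamma_h(\pm X,\pm X')|\le|\Gamma_h(\pm H_*1_{A_+},\pm H_*1_{A'_+})|+\eta S .$$

**Proof.** Suppose $X=H1_A$ and $X'\le H1_{A'}$, with $H$ large and $H\le a^{-6}$. Put
$$t=H^{1/3},\qquad\rho=H^{-1/12},\qquad D=t1_{A^c},\qquad\kappa=2m^{\mathfrak m+D}_{X/2}.$$
Proposition 5.1(a) and (I2) give $\kappa\le CH^{1/3}$. Lemma 4.1(b), with the mass raised by $t$ on $A$, gives $\kappa\le CH\,G^t1_A$. Let $A_\rho$ be the $\rho$-neighbourhood of $A$. By Lemma 4.3,
$$D\kappa\le H^{3/4}1_{A_\rho}+X_1,\qquad\int X_1+\int_{A_\rho^c}\kappa\le CHe^{-cH^{1/12}}S,$$
where $X_1=D\kappa1_{A_\rho^c}$.

Integrate Lemma 4.1(c) against $X'$, along the segment from $h$ to $h\pm X'$. For $-X$, use its image under $\varphi\mapsto-\varphi$. This gives
$$|\Gamma_h(\pm X,\pm X')|\le|\Gamma_h(\pm D\kappa,\pm X')|+(\kappa,X').$$
By (4.2), removing $X_1$ from the first argument costs at most $CH^{1/3}\int X_1$. We may therefore replace $H1_A$ by $H^{3/4}1_{A_\rho}$, at a cost of $CH^2e^{-cH^{1/12}}S$. Then we do the same with $X'$.

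Iterate this step, starting from $H=a^{-6}$, for as long as $H>H_*$. If $H_*$ is large, the successive values of $\rho$ add up to at most $1$, and the costs add up to at most $\eta S$. ∎

### 8.2 Proof of Proposition 3.3

A moderate boundary condition creates a field of size at most $a^{-6}$. By Proposition 5.1(a), the conditional mean at any free site is at most $Ca^{-2}$ in absolute value. By (I4) and (5.9), the conditional variance is at most $Ca^{-d}$. Chebyshev's inequality and a union bound over the $(L/a)^d$ sites prove the first assertion, because $R^2=a^{-7}$.

In the rest of the proof, $\Psi$, $m$ and $\Gamma$ without superscript refer to one gap $N$, with infinite mass outside $N$. For boundary values $\zeta,\omega$ on its two faces, set $K(\zeta,\omega)=e^{\Psi(h)/\varepsilon}$, where $h$ is the field they create. The kernel $K$ is invariant under a global change of sign. By (I1), the mixed derivatives of $\log K$ are nonnegative.

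Fix $\eta_1>0$ and take $H_*=H_*(\eta_1)$ from Lemma 8.1. Let $X_*$ and $X'_*$ equal $H_*$ within distance $2$ of the first and second face of $N$ respectively, and zero elsewhere. Constants $C_*$ may depend on $H_*$ but not on $w$.

**Proof of (3.1).** By the Markov property, $\mu_a(\zeta\mid\omega)$ is proportional to $q(\zeta)\mathbf K(\zeta,\omega)$. Here $q$ is even and $\mathbf K$ is the product of the kernels of the two gaps. For moderate $\zeta,\zeta',\omega$, the sign of the mixed derivatives gives
$$\frac{\mathbf K(\zeta,\omega)}{\mathbf K(\zeta,R)}\ge\frac{\mathbf K(R,\omega)}{\mathbf K(R,R)},\qquad\frac{\mathbf K(\zeta',\omega)}{\mathbf K(R,\omega)}\le\frac{\mathbf K(\zeta',-R)}{\mathbf K(R,-R)} .$$
Integrate the second inequality against $q$ over moderate $\zeta'$, which carry at least half of the conditional probability. By symmetry, the integral of $q\,\mathbf K(\cdot,-R)$ equals that of $q\,\mathbf K(\cdot,R)$. We obtain
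$$\mu_a(\zeta\mid\omega)\ge\frac12\Big(\frac{K(R,-R)}{K(R,R)}\Big)^2\pi_k(\zeta). \tag{8.1}$$

For any two fields,
$$\Psi(X+X')-\Psi(X-X')=\Gamma_0(X,X')-\Gamma_0(X,-X').$$
Lemma 8.1, applied to both terms, gives
$$\varepsilon\log\frac{K(R,R)}{K(R,-R)}\le\Psi(X_*+X'_*)-\Psi(X_*-X'_*)+2\eta_1S. \tag{8.2}$$

We now return to the whole torus. Let $h_+$ equal $H_*$ within distance $2$ of the planes $x_1\in w\mathbb Z$, and zero elsewhere. Let $h_-$ be the same field with signs alternating from one plane to the next. An infinite mass on these planes splits the torus into $L/w$ copies of $N$. By (I2),
$$\frac Lw\big[\Psi(X_*+X'_*)-\Psi(X_*-X'_*)\big]\le\Psi^0(h_+)-\Psi^0(h_-). \tag{8.3}$$

Consider the equation
$$-y''+U'(y)=H_*1_{[-2,2]}$$
on the line. It has a solution $y\ge1$ that converges exponentially to $1$, obtained by minimising the associated functional, which is convex on $\{y\ge1\}$. Let $u_+(x_1)\ge1$ be $w$-periodic, equal to $y$ within distance $w/8$ of each plane, and smoothly cut off to $1$ beyond distance $w/4$.

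Then $h_++\Delta u_+=U'(u_+)$, up to an error whose $L^1$-norm per period is $\delta_w+o_a(1)$. Here $\delta_w\to0$ as $w\to\infty$. For $u\ge1$, Proposition 5.1(b) reads
$$p(0,U'(u))\le uU'(u)-U(u)+o(1).$$
Apply (I6) with $v=\nabla u_+$ and the field $h_++\Delta u_+$. This gives
$$\Psi^0(h_+)\le(h_+,u_+)-V[u_+]+(\delta_w+o(1))L^d/w .$$

Let $u_-$ equal $\pm u_+$ near the planes, with the sign of $h_-$. In each of the flat stretches between them, join the two signs by a truncated kink. Proposition 5.1(c) gives
$$\Psi^0(h_-)\ge(h_-,u_-)-V[u_-]-o(1)L^d\ge(h_+,u_+)-V[u_+]-(\sigma+\delta_w+o(1))L^d/w .$$
By (8.3), the right-hand side of (8.2) is at most $(\sigma+2\eta_1+2\delta_w+o(1))S$. Together with (8.1), this proves (3.1) when $\eta_1$ is small and $w$ is large.

**Proof of (3.2).** Take $N=N_k$. Under $\pi_{k+1}$, let $\zeta'$ and $\omega$ be the values of the field on the two faces of $N$. Let $g$ be the field they create in $N$, and let $\mathcal G$ be the event that they are moderate. Conditioning on $\omega$, we find
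$$\frac{\pi_{k+1}(\zeta)}{\pi_k(\zeta)}=\pi_{k+1}\Big[\frac{K(\zeta,\omega)\,K(\zeta',R)}{K(\zeta,R)\,K(\zeta',\omega)}\Big].$$
On $\mathcal G$ the integrand decreases when $\zeta$ is replaced by $R$. It then equals $e^{-\Gamma_g(X,X')/\varepsilon}$, where $X$ and $X'$ are the fields created by $R-\zeta'$ and $R-\omega$. By Jensen's inequality and Lemma 8.1,
$$\frac{\pi_{k+1}(\zeta)}{\pi_k(\zeta)}\ge\frac12\exp\Big\{-\frac2\varepsilon\Big(\pi_{k+1}[1_{\mathcal G}\Gamma_g(X_*,X'_*)]+\eta_1S\Big)\Big\}. \tag{8.4}$$
It remains to show that the expectation in the exponent is small compared with $S$.

Measure $x_1$ from the first face of $N$. For $z\in[w/4,w/2]$, apply Lemma 4.1(d) with $D=t_01_{N\cap\{x_1>z\}}$. By Lemma 4.1(b), Lemma 4.3 and Proposition 5.1(a), the corresponding $\kappa$ is at most $C_*e^{-c(x_1-z)}$ on the support of $D$. Averaging over $z$ gives
$$\Gamma_g(X_*,X'_*)\le\frac{C_*}w\int_N(m_{g+X_*+X'_*}-m_g)+C_*e^{-cw}S. \tag{8.5}$$
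By (I4), the integrand lies in $[0,C_*]$. So, at a cost of $C_*S/w$, we may restrict the integral to the set $N'$ of points at distance at least $8$ from the faces.

We bound the first magnetisation from above. On $\mathcal G$ we have $g+X_*+X'_*\le\bar X$, where $\bar X$ equals $a^{-6}$ within distance $2$ of the faces and vanishes elsewhere. For $0<\theta\le1$, convexity gives
$$\theta\int_{N'}m_{\bar X}\le\Psi(\theta1_{N'})+\Gamma_0(\bar X,\theta1_{N'}).$$
The last term is at most $CS$, by Lemma 8.1 with $\eta=1$ and by (4.2). The first is at most $|N'|p(0,\theta)$, by (I2) and (I6). Using (7.3), we conclude that on $\mathcal G$
$$\int_{N'}m_{g+X_*+X'_*}\le(1+\theta+o(1))|N'|+CS/\theta. \tag{8.6}$$

We bound the second magnetisation from below. Let $B\subset N'$ and $B'\subset O_{k+1}$ be unit cells. By (I2), given any moderate values on $O_{k+1}$, the conditional mean of $\varphi_B$ is at most $\pi_{k+1}[\varphi_B]$ in absolute value. Corollary 7.2 therefore gives
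$$\pi_{k+1}[\varphi_B]\ge\mu_a[\varphi_B\tilde\varphi_{B'}]-o_a(1)\ge1-o(1).$$
By (I4) and (5.9), the variance of $\int_{N'}\varphi$ under $\pi_{k+1}$ is bounded uniformly in $a$. Since $\pi_{k+1}(\mathcal G^c)=o_a(1)$, it follows that
$$\pi_{k+1}\Big[1_{\mathcal G}\int_{N'}m_g\Big]\ge(1-o(1))|N'|. \tag{8.7}$$

Inserting (8.6) and (8.7) in (8.5), we arrive at
$$\pi_{k+1}[1_{\mathcal G}\Gamma_g(X_*,X'_*)]\le C_*\Big(\theta+\frac1{\theta w}+e^{-cw}+o(1)\Big)S .$$
Choose $\eta_1$ small, which fixes $C_*$. Then choose $\theta$ small, and finally $w$ large. With these choices (8.4) gives (3.2). ∎
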